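\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Cocycles on the line have fixed sections]{Cocycles of higher-rank and Kazhdan semisimple groups on the line have fixed sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a semisimple group, real or nonarchimedean, that has rank at least two or is locally isomorphic to $\Sp(n,1)$ with $n\ge2$ or to $F_4^{-20}$. We show that every $\Homeo^+(\R)$-valued cocycle over an irreducible probability-preserving action of~$G$ is semiconjugate to the trivial cocycle, provided that one simple factor has a spectral gap. No integrability or smoothness is assumed. Consequently, a simple Lie group with finite center has property~(T) exactly when all of its cocycles on the line have fixed sections. Also, every ergodic invariant random order on a lattice in such a group is, apart from ties, the order of the values of a stationary process with an atomless marginal. In higher rank, the proof shows that orbits of singular tori are bounded in probability, and then applies bounded generation in~$G$ itself.
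\end{abstract}

\maketitle

\section{Introduction}

Extending \cite{Witte}, L.~Lifschitz and D.~Morris \cite{LM,LM2} proved that many isotropic $S$-arithmetic groups cannot act nontrivially on the line, and conjectured the same for all arithmetic groups of higher rank. B.~Deroin and S.~Hurtado \cite{DH} have since proved this for irreducible lattices in real semisimple groups with finite center and rank at least two. Their method also applies to $p$-adic groups \cite{Morris}.

A rigidity theorem for a lattice $\Gamma$ in~$G$ often has a stronger form, in which $G/\Gamma$ is replaced by a general probability-preserving $G$-space, and homomorphisms are replaced by cocycles. For linear representations, this is R.~J.~Zimmer's cocycle superrigidity theorem \cite{Zimmer}. For \'E.~Ghys's theorem on the circle \cite{Ghys}, it is due to D.~Witte and Zimmer \cite{WZ} (see also \cite{BFS}). We prove the corresponding theorem for the line, and include the Kazhdan groups of rank one.

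\begin{defn}
Let a locally compact second countable group $G$ act on a standard probability space $(X,\mu)$, preserving~$\mu$.
\begin{itemize}
\item A \emph{cocycle} is a Borel map $\alpha\colon G\times X\to\Homeo^+(\R)$, such that, for all $g,h\in G$, we have $\alpha(gh,x)=\alpha(g,hx)\,\alpha(h,x)$ for a.e.~$x$.
\item A \emph{section} is a measurable function $\sigma\colon X\to\R$, modulo null sets. The group acts on sections by $(g\sigma)(gx)=\alpha(g,x)\,\sigma(x)$.
\item A closed subgroup of~$G$ has a \emph{spectral gap} if it has no almost invariant vectors in the space $L^2_0(X)$ of functions with mean zero.
\end{itemize}
By a \emph{simple group} we mean either a connected, noncompact, simple Lie group with finite center, or the group of rational points of a simply connected, isotropic, absolutely almost simple algebraic group over a nonarchimedean local field. The \emph{rank} of a product of simple groups is the sum of their split ranks.
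\end{defn}

\begin{thm}\label{Main}
Let $G$ be a finite product of simple groups, and assume that either
\begin{enumerate}
\item\label{Main-high} $\rank G\ge2$, or
\item\label{Main-one} $G$ is locally isomorphic to $\Sp(n,1)$, with $n\ge 2$, or to $F_4^{-20}$.
\end{enumerate}
Suppose $G$ acts on $(X,\mu)$, preserving~$\mu$, so that every simple factor is ergodic and at least one of them has a spectral gap. Then every cocycle $\alpha\colon G\times X\to\Homeo^+(\R)$ has a fixed section.

Moreover, $\alpha$ is semiconjugate to the trivial cocycle. More precisely, there is a Borel function $F\colon X\times\R\to\R$, such that
\begin{itemize}
\item[(a)] for a.e.~$x$, the function $F(x,\cdot)$ is continuous, nondecreasing, and onto;
\item[(b)] for each $g\in G$ and a.e.~$x$, we have $F\bigl(gx,\alpha(g,x)t\bigr)=F(x,t)$ for all~$t$;
\item[(c)] for each $r\in\R$ and a.e.~$x$, the equation $F(x,t)=r$ has exactly one solution.
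\end{itemize}
\end{thm}

The spectral gap is automatic if some factor has Kazhdan's property~(T). In general it cannot be omitted, and the semiconjugacy need not be a conjugacy (see Remark~\ref{Sharp}). For simple groups, the list in the theorem is complete:

\begin{cor}\label{Kazhdan}
A simple group $G$ has property~\textup{(T)} if and only if every $\Homeo^+(\R)$-valued cocycle over every ergodic probability-preserving action of~$G$ has a fixed section.
\end{cor}

The theorem can also be stated in terms of orders. Let $\Ord(\Gamma)$ be the compact space of all total orders on a countable group~$\Gamma$, on which $\Gamma$ acts by left translation. An invariant probability measure on this space is an \emph{invariant random order} \cite{AMR,GLM}. Left-invariant orders are the Dirac measures among these. Every group has other examples: attach a stationary family of real random variables to its elements, order the elements by these values, and break ties at random. For Kazhdan lattices, every example arises from such a family:

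\begin{cor}\label{IRO}
Let $\Gamma$ be a lattice in a simple group with property~\textup{(T)}, and let $\mu$ be an ergodic invariant random order on~$\Gamma$. Then there is a Borel function $f\colon\Ord(\Gamma)\to[0,1]$, uniformly distributed under~$\mu$, such that, for a.e.\ order~$\omega$ and all $\gamma,\gamma'\in\Gamma$,
\[ f(\gamma^{-1}\omega)<f(\gamma'^{-1}\omega)\quad\Longrightarrow\quad\gamma\prec_\omega\gamma' .\]
\end{cor}

On the circle, the invariant measure provided by \cite{WZ} may be atomic, and then it says nothing about the complementary arcs. Theorem~\ref{Main} deals with these arcs:

\begin{cor}\label{Circle}
Let $G$ be a connected simple Lie group with finite center and real rank at least two. Every $\Homeo^+(S^1)$-valued cocycle over an ergodic probability-preserving action of~$G$ is semiconjugate, by continuous monotone maps of degree one, to a cocycle of rotations.
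\end{cor}

When $X=G/\Gamma$, Theorem~\ref{Main} says that every orientation-preserving action of~$\Gamma$ on~$\R$ has a fixed point. Applying this to the complementary intervals of the fixed set shows that the action is trivial. The required spectral gap is known for irreducible lattices in real groups (see \cite{KS}) and for congruence $S$-arithmetic groups over number fields \cite{Clozel}. Thus, Sections~\ref{FixedSect} and~\ref{HighSect} contain a short independent proof of the theorem of Deroin and Hurtado quoted above. Part~(\ref{Main-one}) covers the lattices in $\Sp(n,1)$ and $F_4^{-20}$, which were left open in~\cite{DH}. Our arguments depend on the total order of the line, and we make no claim about fibers of higher dimension.

The strategy of \cite{LM} is to prove that certain subgroups have bounded orbits, and then to use bounded generation. We follow that strategy in the ambient group~$G$, where bounded generation comes from the Cartan decomposition. Let us say that a subset $B$ of~$G$ is \emph{$\alpha$-bounded} if, for every section~$\sigma$,
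\[ \lim_{b\to\infty}\ \sup_{g\in B}\ \mu\{\,|g\sigma|>b\,\}=0 .\]
Part~(\ref{Main-high}) is reduced to the following statement, which does not require semisimplicity.

\begin{thm}\label{Bdd}
Let $\alpha$ be a cocycle over a probability-preserving action of a locally compact second countable group~$G$. Suppose that
\begin{itemize}
\item $K$ is a compact subgroup of~$G$,
\item $L$ is a closed, compactly generated subgroup that has a spectral gap, and
\item $k$ is a natural number.
\end{itemize}
Let $A$ be the set of all $a\in G$, such that $a$ centralizes~$L$ and some product of $k$ conjugates of~$a$ by elements of~$K$ is trivial. Then $A$ is $\alpha$-bounded.
\end{thm}

Several other ideas come from earlier work. Singular tori and their centralizers are central to \cite{Ghys}, and the use of a commuting subgroup with a spectral gap is in the spirit of S.~Popa's work \cite{Popa}. Lemma~\ref{Escape} adapts to cocycles an argument about symmetric random walks on the line from \cite{DKNP}. Part~(\ref{Main-one}) uses the parallel forms in K.~Corlette's Bochner formula \cite{Corlette}. The additional point there is that the formula remains true when it is weighted by the Stieltjes measure of the function to which it is applied (Lemma~\ref{Bochner}).

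\section{Fixed sections}\label{FixedSect}

\begin{notation}
Real numbers are identified with constant sections. The action on sections preserves the order, and $g\{\sigma\le\tau\}=\{g\sigma\le g\tau\}$. In particular,
\begin{equation}\label{inv}
\mu\{g\sigma\le g\tau\}=\mu\{\sigma\le\tau\}.
\end{equation}
With convergence in measure, the sections form a Polish space. The action on it is Borel and by homeomorphisms, so it is continuous \cite[9.16]{Kechris}. Hence, compact sets are $\alpha$-bounded. A product of two $\alpha$-bounded sets is $\alpha$-bounded, because \eqref{inv} gives
\[ \mu\{gh\sigma>b'\}\le\mu\{h\sigma>b\}+\mu\{gb>b'\}, \]
and similarly for lower bounds.

In the rest of this section, $G$ is compactly generated and acts ergodically. Let $m$ be the normalized Haar measure on a symmetric, relatively compact, open neighborhood of the identity that generates~$G$, and let $\pi$ be the representation on $L^2(X)$. If $G$ has a spectral gap, then $\pi(m)$ has norm less than~$1$ on $L^2_0(X)$ \cite[\S G.4]{BHV}.

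Let $\mathcal M$ be the set of measurable families $\nu=(\nu_x)_{x\in X}$ of positive measures on~$\R$ of mass at most~$1$. It is a weak$^*$ compact subset of the dual of $L^1\bigl(X,C_0(\R)\bigr)$. We also regard $\nu$ as a measure on $X\times\R$. The group acts on~$\mathcal M$, and on functions on $X\times\R$, by
\[ (g\nu)_{gx}=\alpha(g,x)_*\nu_x \qquad\text{and}\qquad (gf)\bigl(gx,\alpha(g,x)t\bigr)=f(x,t).\]
The map $\nu\mapsto m*\nu=\int g\nu\,dm(g)$ is weak$^*$ continuous, because it is the adjoint of an operator on $L^1\bigl(X,C_0(\R)\bigr)$.
\end{notation}

\begin{lem}\label{Escape}
Suppose there is no fixed section. If $\nu_n\in\mathcal M$ and $m*\nu_n-\nu_n\to0$ weak$^*$, then $\nu_n\to0$ weak$^*$. In particular, $G$ is not $\alpha$-bounded.
\end{lem}

\begin{proof}
Let $\nu$ be a limit point, so $m*\nu=\nu$. Put
\[ f(x,t)=\nu_x\bigl((-\infty,t)\bigr)+\tfrac12\nu_x\bigl(\{t\}\bigr).\]
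Then $\int gf\,dm(g)=f$, for a.e.~$x$ and all~$t$. Since $m$ is symmetric, we also have
\[ \iint(gf)^2\,d\nu\,dm(g)=\iint f^2\,d(g^{-1}\nu)\,dm(g)=\int f^2\,d\nu .\]
Therefore $\iint(gf-f)^2\,d\nu\,dm(g)=0$. So, for $m$-a.e.~$g$, the equality $gf=f$ holds $\nu$-a.e. By using $g^{-1}$, we see that it also holds $g\nu$-a.e.

Fix such a~$g$ and a typical~$x$, and let $D(t)=\bigl(\nu_x-(g\nu)_x\bigr)\bigl((-\infty,t]\bigr)$. The product rule for functions of bounded variation gives $d(D^2)=2(f-gf)(x,\cdot)\,dD=0$. Hence $D=0$. Thus, the stabilizer of~$\nu$ has full $m$-measure, so it is all of~$G$. By ergodicity, the mass of~$\nu_x$ is a constant~$c$. If $c>0$, then
\[ \sigma(x)=\min\bigl\{\,t\mid\nu_x\bigl((-\infty,t]\bigr)\ge c/2\,\bigr\} \]
is a fixed section. So $\nu=0$.

For the last assertion, let $\nu_n=\frac1n\sum_{j=1}^n m^{*j}*\delta_0$. If $G$ were $\alpha$-bounded, there would be some~$b$ with $\nu_n\bigl(X\times[-b,b]\bigr)\ge1/2$ for all~$n$.
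\end{proof}

\begin{lem}\label{Semiconj}
If every cocycle over~$X$ has a fixed section, then every cocycle over~$X$ has a function~$F$ as in Theorem~\ref{Main}.
\end{lem}

\begin{proof}
Let $\mathcal F$ consist of the fixed sections of~$\alpha$, together with $\pm\infty$. By ergodicity, any two distinct elements of~$\mathcal F$ satisfy a strict inequality almost everywhere, and $\mathcal F$ is closed under limits of monotone sequences. If $\sigma<\tau$ are in~$\mathcal F$, then $\alpha$ restricts to a cocycle on the intervals $\bigl(\sigma(x),\tau(x)\bigr)$, which we may identify measurably with~$\R$. So $\mathcal F$ has an element strictly between $\sigma$ and~$\tau$.

Thus, the strictly increasing map $\sigma\mapsto\int\arctan\sigma\,d\mu$ has a closed image with no gaps. We may therefore list the fixed sections as $(\tau_r)_{r\in\R}$, in such a way that $r\mapsto\tau_r$ is increasing and respects monotone limits, including those at $\pm\infty$. Let
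\[ F(x,t)=\sup\{\,q\in\Q\mid\tau_q(x)<t\,\}.\]
For a.e.~$x$, the function $q\mapsto\tau_q(x)$ is strictly increasing on~$\Q$, and is unbounded in both directions. Then $F(x,\cdot)$ is finite and nondecreasing, and takes every rational value. This proves~(a). Part~(b) holds because each $\tau_q$ is fixed. Finally, the solutions of $F(x,t)=r$ lie between $\sup_{q<r}\tau_q(x)$ and $\inf_{q>r}\tau_q(x)$, both of which equal $\tau_r(x)$ for a.e.~$x$.
\end{proof}

So, to prove Theorem~\ref{Main}, it suffices to find one fixed section.

\section{Proofs of Theorem~\ref{Bdd} and Theorem~\ref{Main}(\ref{Main-high})}\label{HighSect}

\begin{proof}[Proof of Theorem~\ref{Bdd}]
Fix a section~$\sigma$ and some $\epsilon>0$. By taking a convolution power, we obtain a probability measure~$\eta$ on~$L$, with compact support~$C$, such that $\pi(\eta)$ has norm at most~$\epsilon$ on $L^2_0(X)$. Hence, for all measurable $E,B\subset X$,
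\begin{equation}\label{mix}
\int\mu(\ell E\cap B)\,d\eta(\ell)\ge\mu(E)\,\mu(B)-\epsilon .
\end{equation}

We first construct a $K$-fixed section that is usually far above~$\sigma$. Since $C^{-1}$ and~$K$ are $\alpha$-bounded, there are constants $c$ and~$c'$, such that
\[ \mu\{\ell^{-1}\sigma>c\}\le\epsilon\ \text{ for }\ell\in C
\qquad\text{and}\qquad
\mu\{\kappa c'<c\}=\mu\{c'<\kappa^{-1}c\}\le\epsilon\ \text{ for }\kappa\in K .\]
Let $\rho(x)$ be the least median of the function $\kappa\mapsto(\kappa c')(x)$, with respect to the Haar probability measure on~$K$. Then $\rho$ is fixed by~$K$, and Markov's inequality gives $\mu\{\rho<c\}\le2\epsilon$. Therefore, for a suitable constant~$b$,
\begin{equation}\label{between}
\mu\{\sigma>\ell\rho\}\le3\epsilon\qquad\text{and}\qquad\mu\{\ell\rho>b\}\le\epsilon\qquad\text{for all }\ell\in C .
\end{equation}

Now let $a\in A$, and put
\[ E=\{a\rho\le\rho\}\qquad\text{and}\qquad B=\{a\sigma>b\}. \]
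Write $a_1\cdots a_k=e$, where each $a_i$ is a $K$-conjugate of~$a$, and let $\rho_i=a_1\cdots a_i\rho$. Because $K$ fixes~$\rho$, we see from \eqref{inv} that
\[ \mu\{\rho_i\le\rho_{i-1}\}=\mu\{a_i\rho\le\rho\}=\mu(E).\]
Since $\rho_k=\rho_0$, these $k$ sets cover~$X$. So $\mu(E)\ge1/k$.

For $\ell\in C$, we have $\ell E=\{a\ell\rho\le\ell\rho\}$, because $a$ commutes with~$\ell$. By \eqref{inv} and~\eqref{between}, the inequalities
\[ a\sigma\le a\ell\rho\le\ell\rho\le b \]
therefore hold on all of~$\ell E$, except a set of measure at most~$4\epsilon$. This means $\mu(\ell E\cap B)\le4\epsilon$. Then \eqref{mix} yields $\mu(B)\le5k\epsilon$.

The constant~$b$ does not depend on~$a$, so this is the required upper bound. The lower bound follows by reversing the orientation of~$\R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}\textup{(\ref{Main-high})}]
Write $G=G_1\times\cdots\times G_s$, where $G_1$ has a spectral gap. The structure theory used below can be found in \cite[Chap.~I]{Margulis}.

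Let $S_i$ be a maximal split torus of~$G_i$, with Weyl group~$W_i$. (For a Lie group, $S_i$ means the exponential of a Cartan subspace, and a cocharacter means a one-parameter subgroup of it.) Some compact subgroup~$K_i$ of~$G_i$ contains representatives of all the elements of~$W_i$. By the Cartan decomposition, $G_i=C_iS_iC_i$ for a compact set~$C_i$.

We claim that $G_i$ is $\alpha$-bounded if some nontrivial cocharacter~$\lambda$ of~$S_i$ centralizes a closed, compactly generated subgroup~$L$ that has a spectral gap. Indeed, $W_i$ acts irreducibly and nontrivially on the real vector space spanned by the cocharacters. Hence $\sum_{w\in W_i}w\lambda=0$, so
\[ \prod_{w\in W_i}waw^{-1}=e\qquad\text{for every $a$ in the image of~$\lambda$.}\]
By Theorem~\ref{Bdd}, with $k=|W_i|$, this image is $\alpha$-bounded. So is the product of its $W_i$-conjugates. That product is cocompact in~$S_i$, since the cocharacters $w\lambda$ span. This proves the claim.

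Suppose $s=1$. Then $G$ contains a subgroup locally isomorphic or isogenous to $\SL_3$ or~$\Sp_4$ \cite[\S1.6]{BHV}. That group has a parabolic subgroup $\GL_2\ltimes V$, where $V$ is the standard representation or the space of symmetric $2\times2$ matrices. Let $L$ be the subgroup of~$G$ that corresponds to~$\SL_2$, and let $\lambda$ come from the center of~$\GL_2$. After a conjugation, $\lambda$ takes values in~$S_1$. Kazhdan's argument shows that $L$ has a spectral gap. Namely, $V$ has no nonzero invariant vector in $L^2_0(X)$, by the Howe--Moore theorem. So the spectral measures of almost $L$-invariant unit vectors would yield an $\SL_2$-invariant mean on the Borel subsets of $\widehat V\smallsetminus\{0\}$, and there is no such mean \cite[\S\S1.4--1.5]{BHV}. Hence $G$ is $\alpha$-bounded, and Lemma~\ref{Escape} provides a fixed section.

Suppose $s\ge2$. The claim, with $L=G_1$, shows that $G'=G_2\times\cdots\times G_s$ is $\alpha$-bounded. Since $G'$ is ergodic, the set of $G'$-fixed sections is totally ordered, and it is nonempty by Lemma~\ref{Escape}. The group $G_1$ acts on this set, preserving the order, so its elements of finite order act trivially. These elements generate~$G_1$, because some of them are noncentral and every proper normal subgroup of~$G_1$ is central. Therefore, every $G'$-fixed section is fixed by~$G$.
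\end{proof}

\section{Proof of Theorem~\ref{Main}(\ref{Main-one})}

\begin{notation}
Let $M=G/K$ be the symmetric space, with base point~$o$ and Laplacian $\Delta=\tr\nabla^2$. Normalize Haar measure so that it projects to the Riemannian volume. Fix a smooth, compactly supported, radial probability density~$w_0$ on~$M$. For $0<\epsilon\le1$, let
\[ w=\int_0^\infty\epsilon e^{-\epsilon s}\,e^{s\Delta}w_0\,ds .\]
This is a smooth, positive, radial probability density, and $\Delta w=\epsilon(w-w_0)$. All constants below are independent of~$\epsilon$.
\end{notation}

On the $2$-neighborhood of the support of~$w_0$, the function $w/\epsilon$ is bounded below by a positive constant. So $|\Delta w|\le Cw$ on all of~$M$. Harnack's inequality and interior elliptic estimates now give
\begin{equation}\label{harnack}
w(p)\le C\,w(q)\ \text{ if }\operatorname{dist}(p,q)\le1,\qquad\text{and}\qquad|\nabla^jw|\le C_j\,w .
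\end{equation}

Fix an increasing homeomorphism $\varphi\colon\R\to(0,1)$, and regard it as a function on $X\times\R$. For each $p\in M$, define functions on $X\times\R$ by
\[ u(p)=\int_Gw(g^{-1}p)\,g\varphi\,dg\qquad\text{and}\qquad u_0(p)=\int_Gw_0(g^{-1}p)\,g\varphi\,dg .\]
They are smooth in~$p$, and are continuous probability distribution functions in the variable $t\in\R$. We have $u(hp)=h\,u(p)$ for $h\in G$, and
\begin{equation}\label{resolvent}
\Delta u=\epsilon(u-u_0),\qquad\text{so}\qquad|\Delta u|\le\epsilon .
\end{equation}
From now on, $\nabla$ acts on~$p$, and $d$ is the Stieltjes differential in~$t$. By~\eqref{harnack}, each $\nabla^ju$ with $j\ge1$ is continuous and of bounded variation in~$t$, with bounds independent of $p$ and~$x$. It tends to~$0$ as $t\to\pm\infty$, because $\int_Gw(g^{-1}p)\,dg=1$ for every~$p$.

For an expression such as $\Psi=|\nabla u|^2\,du$, let $\E[\Psi]$ be its integral over $t\in\R$ and $x\in X$. Stieltjes integrals are unchanged by increasing homeomorphisms of~$\R$, and $\mu$ is invariant. So $\E[\Psi]$ is a $G$-invariant tensor field on~$M$. Thus, it is constant if $\Psi$ is a scalar, and zero if $\Psi$ is a vector. The bounds~\eqref{harnack} justify differentiating under~$\E$, so
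\begin{equation}\label{div}
\E[\operatorname{div}\Psi]=0
\end{equation}
for each of the vector expressions~$\Psi$ used below. Put $\mathcal E=\E\bigl[|\nabla u|^2\,du\bigr]$.

\begin{lem}\label{Variance}
With respect to the probability measure $du_0(o)\,d\mu$ on $X\times\R$, the variance of $u(o)$ is $\frac1{12}-\mathcal E/\epsilon$.
\end{lem}

\begin{proof}
Apply \eqref{div} to $\nabla u\,du$. Since $\int\nabla u\cdot d\nabla u=0$, we obtain $\E[\Delta u\,du]=0$. By~\eqref{resolvent}, this says $\E[u_0\,du]=\frac12$. Hence $\E[u\,du_0]=\frac12$.

Next, apply \eqref{div} to $u\,\nabla u\,du$, and integrate by parts in~$t$:
\[ 0=\mathcal E+\E[u\,\Delta u\,du]+\tfrac12\E\bigl[u\,d|\nabla u|^2\bigr]=\tfrac12\mathcal E+\E[u\,\Delta u\,du].\]
Therefore
\[ \mathcal E=2\epsilon\,\E[u(u_0-u)\,du]=\epsilon\bigl(\tfrac13-\E[u^2\,du_0]\bigr).\]
So the variance is $\frac13-\mathcal E/\epsilon-\frac14$.
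\end{proof}

\begin{lem}\label{Bochner}
We have $\E\bigl[|\nabla^2u|^2\,du\bigr]\le C\,\E\bigl[(\Delta u)^2\,du\bigr]$.
\end{lem}

\begin{proof}
The space $M$ has a $G$-invariant parallel form~$\Phi$ whose stabilizer in $\GL(T_pM)$ is compact \cite[\S1]{Corlette}. (Its degree is~$4$ in the quaternionic case and~$8$ in the Cayley case.) In an orthonormal frame, let a matrix~$N$ act on forms by $\sum_{i,j}N_{ij}\,e^i\wedge\iota_{e_j}$. This is a representation of the Lie algebra of matrices, in which transposes act as adjoints. Since $K$ is irreducible on~$T_oM$, there is a constant $c>0$ with $\langle N\Phi,\Phi\rangle=c\tr N$ for all~$N$.

For symmetric~$H$, define a matrix $B(H)$ by requiring
\[ B(H)\cdot N=\bigl\langle H\Phi-(\tr H)\Phi,\ N\Phi\bigr\rangle=\langle H\Phi,N\Phi\rangle-c\,(\tr H)(\tr N)\]
for all~$N$. We need four properties of~$B$.
\begin{enumerate}
\item[(i)] $B(H)$ is symmetric. Indeed, if $N$ is skew, then $2\langle H\Phi,N\Phi\rangle=\langle[H,N]\Phi,\Phi\rangle=0$.
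\item[(ii)] $B(H)\cdot H'=B(H')\cdot H$ for symmetric $H$ and~$H'$. This is clear from the definition.
\item[(iii)] $B(H)\cdot H\ge c'|H|^2-c(\tr H)^2$, for some $c'>0$. Indeed, a compact group contains no one-parameter subgroup generated by a nonzero symmetric matrix, so $H\Phi\ne0$ when $H\ne0$.
\item[(iv)] $B(\nabla^2f)$ is divergence free, for every smooth function~$f$.
\end{enumerate}
To see~(iv), let $d_M$ and $d_M^*$ be the exterior derivative and its adjoint, and let $H=\nabla^2f$. Since $\Phi$ is parallel, we have $H\Phi-(\tr H)\Phi=d_M^*(d_Mf\wedge\Phi)$. Also, if $Y$ is a compactly supported vector field and $N_{ij}=\nabla_iY_j$, then $N\Phi=d_M(\iota_Y\Phi)$. Exact and coexact forms are orthogonal, so $\int_MB(H)\cdot\nabla Y=0$, as required.

Let $\beta=B(\nabla^2u)$, and put
\[ I=\E\bigl[(\beta\cdot\nabla^2u)\,du\bigr],\qquad J=\E\bigl[\beta(\nabla u,d\nabla u)\bigr],\qquad J'=\E\bigl[(d\beta)(\nabla u,\nabla u)\bigr].\]
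By (i) and~(iv), both $\beta$ and $d\beta$ are symmetric and divergence free. Applying \eqref{div} to the three vectors $(\beta\nabla u)\,du$, $\ u\,\beta\,d\nabla u$, and $u\,(d\beta)\nabla u$ gives
\[ I+J=0,\qquad J+\E\bigl[u\,\beta\cdot d\nabla^2u\bigr]=0,\qquad J'+\E\bigl[u\,d\beta\cdot\nabla^2u\bigr]=0 .\]
By~(ii), the last two equations show that $J=J'$. On the other hand, $\beta(\nabla u,\nabla u)$ vanishes at $t=\pm\infty$, so
\[ 0=\E\bigl[d\bigl(\beta(\nabla u,\nabla u)\bigr)\bigr]=J'+2J .\]
Hence $J=0$, so $I=0$. Since $du$ is a positive measure, the lemma now follows from~(iii).
\end{proof}

Let $D$ be the unit ball about~$o$. It carries no nonzero parallel vector field, so Rellich's theorem gives $\int_D|\nabla f|^2\le C\int_D|\nabla^2f|^2$ for all smooth~$f$ on~$\overline D$. Apply this to~$u$, for fixed $x$ and~$t$, and integrate against $du(o)\,d\mu$. By~\eqref{harnack}, the measures $du(p)$ and $du(o)$ are within a constant factor of each other for $p\in D$. Therefore, by Lemma~\ref{Bochner} and~\eqref{resolvent},
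\[ \mathcal E\le C\,\E\bigl[|\nabla^2u|^2\,du\bigr]\le C'\epsilon^2 .\]
Write $f_\epsilon=u(o)$. Lemma~\ref{Variance} now tells us that
\begin{equation}\label{twelfth}
\text{the variance of $f_\epsilon$ with respect to $du_0(o)\,d\mu$ tends to $\tfrac1{12}$ as $\epsilon\to0$.}
\end{equation}

Suppose there is no fixed section. Let $m$ be the normalized Haar measure on $\{\,g\mid go\in D\,\}$. Then $\int gf_\epsilon\,dm(g)$ is the average of~$u$ over~$D$. By Green's formula, this differs from $u(o)$ by at most $C\sup|\Delta u|$, so
\begin{equation}\label{almost}
\Bigl|\int gf_\epsilon\,dm(g)-f_\epsilon\Bigr|\le C\epsilon .
\end{equation}
Hence Lemma~\ref{Escape} applies to the families of measures $df_\epsilon$, and shows that they tend to~$0$ weak$^*$. Put $\psi_\epsilon(x)=f_\epsilon(x,0)$. Then, for every~$T$,
\begin{equation}\label{flat}
\sup_{|t|\le T}|f_\epsilon(x,t)-\psi_\epsilon(x)|\to0\qquad\text{in }L^2(X).
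\end{equation}
For each~$g$, we have $(gf_\epsilon)(gx,0)=f_\epsilon\bigl(x,(g^{-1}0)(x)\bigr)$. So \eqref{flat} implies that $(gf_\epsilon)(\cdot,0)-\pi(g)\psi_\epsilon\to0$ in $L^2(X)$. By \eqref{almost} and dominated convergence, it follows that $\pi(m)\psi_\epsilon-\psi_\epsilon\to0$. The spectral gap then yields $\psi_\epsilon-\int\psi_\epsilon\,d\mu\to0$ in $L^2(X)$.

The measure $du_0(o)\,d\mu$ does not depend on~$\epsilon$. So, using \eqref{flat} once more, we conclude that the variance of~$f_\epsilon$ tends to~$0$. This contradicts~\eqref{twelfth}, and completes the proof of Theorem~\ref{Main}.

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{Kazhdan}]
The simple groups with property~(T) are exactly those listed in Theorem~\ref{Main} (see \cite{BHV}), and all of their ergodic actions have a spectral gap.

If $G$ does not have property~(T), then it has an orthogonal representation with almost invariant vectors, but no nonzero invariant vector. Such a representation has an unbounded $1$-cocycle~$b$ \cite[\S2.12]{BHV}. The associated Gaussian action \cite[\S A.7]{BHV} is ergodic, by the Howe--Moore theorem, and $b(g)$ is a centered Gaussian variable on it, with variance $\|b(g)\|^2$. The formula $g\sigma=\sigma\circ g^{-1}+b(g)$ is the action on sections of a cocycle of translations. If $\sigma$ were fixed, the variables $b(g)=\sigma-\sigma\circ g^{-1}$ would be bounded in probability. They are not, because their variances are unbounded.
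\end{proof}

\begin{proof}[Proof of Corollary~\ref{IRO}]
Let $X=\Ord(\Gamma)$. Any cocycle of~$\Gamma$ over~$X$ induces a cocycle of~$G$ over the ergodic space $(G\times X)/\Gamma$, and the two have the same fixed sections. Thus, by Theorem~\ref{Main}, Lemma~\ref{Semiconj} applies to the action of~$\Gamma$ on~$X$.

For $\omega\in X$, order $\Gamma\times\Q$ lexicographically, using $\omega$ on the first coordinate. The back-and-forth construction gives order isomorphisms $j_\omega\colon\Gamma\times\Q\to\Q$ that are Borel in~$\omega$. The maps $j_{\gamma\omega}\circ\gamma\circ j_\omega^{-1}$ extend to homeomorphisms of~$\R$, and form a cocycle. Let $F$ be given by Lemma~\ref{Semiconj}, and put $f_0(\omega)=F\bigl(\omega,j_\omega(e,0)\bigr)$. By~(b),
\[ f_0(\gamma^{-1}\omega)=F\bigl(\omega,j_\omega(\gamma,0)\bigr),\]
and this is a nondecreasing function of~$\gamma$ with respect to~$\prec_\omega$.

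Suppose $f_0=r$ on a set of positive measure. By Poincar\'e recurrence, for a.e.~$\omega$ in this set, there is some $\gamma\ne e$ with $f_0(\gamma^{-1}\omega)=r$. This contradicts~(c). So the distribution function of~$f_0$ is continuous, and we let $f$ be its composition with~$f_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Circle}]
Under these hypotheses, Witte and Zimmer \cite{WZ} proved that there is an invariant family $(\nu_x)$ of probability measures on~$S^1$. It suffices to find such a family without atoms, for then the maps $t\mapsto\nu_x\bigl([0,t]\bigr) \bmod 1$ are the desired semiconjugacy.

If the nonatomic part of~$\nu$ is nonzero, we normalize it. Otherwise, the atoms of greatest mass form an invariant family of finite sets, of constant size. The complementary arcs are indexed by a finite extension of~$X$, which has finitely many ergodic components. Theorem~\ref{Main} applies over each of them, and the measures $d(\arctan F)$ on the arcs, suitably normalized, form an invariant family without atoms.
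\end{proof}

\begin{rem}\label{Sharp}
(1) The semiconjugacy need not be a conjugacy. In the proof of Corollary~\ref{IRO}, the intervals spanned by the sets $j_\omega(\{\gamma\}\times\Q)$ are permuted freely. A fixed section that entered one of them with positive probability would select an element of~$\Gamma$ equivariantly, which is impossible for an infinite group. So neither this cocycle nor the induced cocycle of~$G$ is a coboundary.

(2) The spectral gap cannot be omitted. Let $G=\SL(2,\R)\times\SL(2,\R)$, and let $\pi_n$ be complementary series representations that tend to the trivial one. Apply the Gaussian construction in the proof of Corollary~\ref{Kazhdan} to $\bigoplus_n\pi_n\boxtimes\pi_n$. Both factors act ergodically, but the resulting cocycle has no fixed section.
\end{rem}

\end{document}
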